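\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=25mm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\ep}{\varepsilon}
\newcommand{\wh}{\widehat}
\newcommand{\prox}{\operatorname{prox}}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cC}{\mathcal C}
\newcommand{\sE}{\mathsf E}
\newcommand{\bS}{\mathbb S}

\begin{document}
\title{Asymptotic expansion for the Lasso\\ in proportional dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent{\it Summary}\
When the number of covariates is proportional to the sample size $n$, the Lasso under isotropic Gaussian design is described to first order by two scalar equations, called state evolution. We prove that this description is the leading term of an Edgeworth expansion of arbitrary order. The result covers additive functionals of the estimator, continuous or not, and every finite separable convex penalty with a unique minimum at zero. The risk has a complete expansion in powers of $1/n$. The distribution function of the squared error and the point probabilities of the number of selected variables have complete expansions in powers of $n^{-1/2}$. Each coordinate of the studentized debiased Lasso is within $O(1/n)$ of the normal law. The proof combines a Kac--Rice density formula with a decomposition of its exponent into nonnegative terms.

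\section{Introduction}
The Lasso is a standard estimator for linear models with many covariates. It is often used when the number $p$ of covariates is comparable with the number $n$ of observations, and then it is not consistent. This paper develops its higher-order distribution theory in that regime.

We observe
\begin{equation}\label{model}
y=X\beta+\ep,
\end{equation}
where $X$ is an $n\times p$ matrix with independent $N(0,1/n)$ entries. For a convex function $\rho$, let
\begin{equation}\label{est}
\wh\beta=\mathop{\rm argmin}_{\beta'\in\R^p}
\Big\{\frac12|y-X\beta'|^2+\sum_{j=1}^p\rho(\beta'_j)\Big\}.
\end{equation}
The Lasso is the case $\rho(x)=\lambda|x|$, $\lambda>0$. According to the first-order theory, $\wh\beta_j$ behaves like a denoised version of $\beta_j+\tau_*Z_j$, where $Z_j$ is standard normal and $\tau_*$ is determined by state evolution. This was predicted by Donoho et al.\ \cite{DMM} and proved by Bayati and Montanari \cite{BM}. Stojnic \cite{Sto} and Thrampoulidis et al.\ \cite{TAH} developed another approach based on Gaussian comparison.

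That theory is a law of large numbers, and much subsequent work concerns its accuracy. Miolane and Montanari \cite{MM} and, for correlated designs, Celentano et al.\ \cite{CMW} bound the deviation of the squared error from its prediction by $n^{-1/4}$, up to logarithms. Li and Wei \cite{LW} obtain $n^{-1/3}\log n$ for the message passing iteration associated with the optimally tuned Lasso. Bellec and Zhang \cite{BZ1} bound the variance of the number of selected variables. Asymptotic normality of debiased estimators is proved in \cite{JM,MM,BZ2}. For smooth losses and penalties, Louart \cite{Lou} proves a central limit theorem, and ridge regression can be studied by random matrix theory. None of these results gives correction terms for the Lasso.

Edgeworth expansions are available when the dimension grows slowly (Mammen \cite{Mam}) and when the support is recovered exactly (Chatterjee and Lahiri \cite{CL}). In both cases the estimator has a stochastic Taylor expansion around the true value, which is not available here. The survey of open problems by Maleki et al.\ \cite[Section 4.6]{Mal} asks whether high-dimensional asymptotics can be refined by higher-order approximations, as the central limit theorem is refined by the Edgeworth expansion.

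We answer this question to all orders for the estimator (\ref{est}). The general results are Theorems \ref{smooth} and \ref{rough}. Among their consequences are the following, where $K$ is arbitrary.
\begin{itemize}
\item The risk satisfies
\[
n^{-1}E|\wh\beta-\beta|^2=\tau_*^2-\sigma^2+\frac{c_1}{n}+\dots+\frac{c_{K-1}}{n^{K-1}}+O(n^{-K}),
\]
where $\sigma^2$ is the mean square of the noise.
\item The distribution function of $|\wh\beta-\beta|^2$ has an Edgeworth expansion with uniform error $O(n^{-K/2})$.
\item For the Lasso, the number of selected variables has a local Edgeworth expansion of the same accuracy. So does the pair of numbers of false and true selections.
\item One-sided confidence intervals based on the debiased Lasso have coverage error $O(1/n)$ in every coordinate, with no correction for skewness.
\end{itemize}
The signal and the noise may be deterministic or random, and the noise need not be Gaussian. Gaussianity of the design and separability of the penalty are used in an essential way. Correlated designs are not treated.

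Our starting point is the joint density of the estimator, its subgradient and the residual norm. The Kac--Rice formula was applied to densities of estimators in fixed dimension by Skovgaard \cite{Sko} and Almudevar et al.\ \cite{AFR}. Zhou \cite{Zho} gave the joint density of the Lasso and its subgradient for a fixed design. In proportional dimension, Maillard et al.\ \cite{MBB} and Asgari et al.\ \cite{AMS} evaluate Kac--Rice integrals for empirical risks on the exponential scale. We need to evaluate such an integral to relative error $n^{-K}$, for a nonsmooth risk. This is possible because the integrand differs from a product measure only through nine scalars, and because the identity in Lemma \ref{decomp} confines these scalars to a window of width $n^{-1/2}$.

Section \ref{s2} specifies the model and states the density formula. Section \ref{s3} decomposes its exponent and proves the localization. The expansions are derived in Section \ref{s4} and applied to particular statistics in Section \ref{s5}. Section \ref{s6} contains the proofs of the density formula and of an a priori bound.

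\section{A model of penalized regression and a density formula}\label{s2}
\subsection{A model of penalized regression}
In (\ref{model}), let $X,\beta_1,\dots,\beta_p,\ep_1,\dots,\ep_n$ be independent. The $\beta_j$ and the $\ep_i$ need not be identically distributed or centered, and they may be constants. Put $\sigma^2=n^{-1}\sum_iE\ep_i^2$. We fix $L\ge1$ and assume the following throughout.
\begin{description}
\item[[A1\!\!]] $\rho:\R\to\R$ is convex, $\rho(0)=0$, and $\rho(x)>0$ for $x\ne0$.
\item[[A2\!\!]] $L^{-1}\le p/n\le L$, $\sigma^2\ge L^{-1}$, and for all $i,j$,
\[
E\exp(\ep_i^2/L)\le2,\qquad E\exp\big((\beta_j^2+\rho'(\beta_j)^2)/L\big)\le2,
\]
where $\rho'$ is the right derivative.
\end{description}
Positive constants $c,C$, including those in $O(\cdot)$, depend only on $\rho$, $L$ and the fixed dimensions and orders in the statement at hand. We take $n$ larger than such a constant. We write $\phi,\Phi$ for the standard normal density and distribution function, $(n)_k=n(n-1)\cdots(n-k+1)$, and
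\[
\prox_\rho(a)=\mathop{\rm argmin}_{a'}\{(a'-a)^2/2+\rho(a')\},\qquad h(x)=x-1-\log x .
\]

By \emph{replication} we mean replacing $(n,p)$ by $(Nn,Np)$, repeating the law of each $\beta_j$ and each $\ep_i$ $N$ times, and letting $N\to\infty$. This preserves [A2].

Let
\[
\wh w=\wh\beta-\beta,\qquad \wh r=y-X\wh\beta,\qquad \wh b=X^\top\wh r,\qquad \wh t=|\wh r|/\sqrt n .
\]
By [A1], $\rho(x)\ge c|x|-C$, so a minimizer exists. Comparing it with $\beta$ gives
\begin{equation}\label{crude}
|\wh r|^2+|\wh\beta|_1\le C\Big(n+|\ep|^2+\sum_j|\beta_j\rho'(\beta_j)|\Big).
\end{equation}
Minimizers are characterized by $\wh b_j\in\partial\rho(\wh\beta_j)$ for all $j$.

\begin{lemma}\label{unique}
The minimizer is almost surely unique.
\end{lemma}
\begin{proof}
All minimizers have the same $\wh r$, hence the same $\wh b$. The difference of two distinct minimizers lies in $\ker X$, so a.s.\ it has at least $n+1$ nonzero coordinates. At each of them, $\wh b_j$ is the slope of an affine piece of $\rho$. These slopes form a countable set that excludes $0$. But for $|I|=n+1$, a fixed nonzero vector belongs to the range of $X_I^\top$ with probability zero. Here $X_I$ consists of the columns indexed by $I$.
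\end{proof}

\subsection{A density formula}
We use Minty's parametrization \cite{Min} of the graph of $\partial\rho$. Given $\beta$ and $x\in\R^p$, put
\begin{equation}\label{minty}
w_j=\prox_\rho(\beta_j+x_j)-\beta_j,\qquad b_j=x_j-w_j,\qquad D_j=\prox_\rho'(\beta_j+x_j),
\end{equation}
with a Borel version of the derivative taking values in $[0,1]$. Then $x_j\mapsto(w_j,b_j)$ is a bijection onto $\{b_j\in\partial\rho(\beta_j+w_j)\}$. The estimator corresponds to $\wh x=\wh w+\wh b$.

Attach a mark $\delta_j\in\{0,1\}$ to each coordinate, and define the measure
\[
\mu(d\beta,d\ep,dx,\delta)=P^{(\beta,\ep)}(d\beta,d\ep)\prod_{j=1}^pD_j^{\delta_j}(1-D_j)^{1-\delta_j}\,dx_j .
\]
Let
\begin{align*}
Y_j&=(w_j^2,\ w_jb_j,\ b_j^2,\ \delta_j,\ \delta_jw_j^2,\ \delta_jw_jb_j,\ \delta_jb_j^2,\ 0),\\
T&=(v,m,B,\kappa,a_1,a_2,a_3,s^2)=\frac1n\sum_{j=1}^pY_j+\Big(0,\dots,0,\frac{|\ep|^2}n\Big),
\end{align*}
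with $s\ge0$. Write $k=n\kappa$ and $z=(T,t)\in\R^9$. For $s,v,t>0$, define
\begin{gather*}
\nu=t+\frac mt,\qquad q=\frac{s^2-\nu^2}{v},\qquad \gamma=\frac{nq}{n-1},\\
H_n(z)=\Big(1-\kappa+\frac{a_3}{t^2}\Big)\Big(1-\frac{(1-\gamma)a_1}{v}\Big)+\frac{(1-\gamma)a_2^2}{vt^2}.
\end{gather*}
Denote by $\psi_n$ the density of $\chi^2_{n-1}/n$, which vanishes on $(-\infty,0]$.

\begin{proposition}\label{density}
On an extension of the probability space there are marks $\wh\delta$ such that, on $\{s>0,v>0,t>0\}$, the law of $(\beta,\ep,\wh x,\wh\delta,\wh t\,)$ has the density
\begin{equation}\label{dens}
\frac{2s}{v}\Big(\frac ts\Big)^{n-1}\psi_n(q)\,\frac{(n)_k}{n^k}\,H_n(z)\prod_{j=1}^p\frac1t\phi\Big(\frac{b_j}t\Big)
\end{equation}
with respect to $\mu\otimes dt$.
\end{proposition}

The proof is in Section \ref{s61}. Outside the indicated set we put $\wh\delta=0$. From now on $P$ and $E$ also refer to this law, and we often omit the hats. For the Lasso, $D_j=1_{\{\beta_j+w_j\ne0\}}$, so $k$ is the number of selected variables on the indicated set.

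For $q>0$ and $\kappa\le1$, write (\ref{dens}) as $\sqrt n\,A_n(z)e^{n\cL(z)}$, where
\begin{equation}\label{L}
\cL(z)=\log\frac ts-\frac{h(q)}2-(1-\kappa)\log(1-\kappa)-\kappa-\frac pn\log(\sqrt{2\pi}\,t)-\frac B{2t^2}.
\end{equation}
We extend $A_n$ to real $k$ by the gamma function. Suppose that $z$ is bounded and $s,v,t$ are bounded away from zero. Stirling's formula then gives $|A_n|\le C\sqrt n\,q^{-3/2}$. If $q$ and $1-\kappa$ are also bounded away from zero, it gives, for every $J$,
\begin{equation}\label{stirling}
A_n(z)=A(z)+\sum_{1\le l<J}n^{-l}A^{(l)}(z)+O(n^{-J}),\qquad
A(z)=\frac{s^2H(z)}{vt\,q^{3/2}\sqrt{\pi(1-\kappa)}} .
\end{equation}
The $A^{(l)}$ are smooth and do not depend on $n$, and $H$ is $H_n$ with $\gamma$ replaced by $q$.

\section{Comparison with the sequence model and localization}\label{s3}
\subsection{The sequence model}
For $\theta=(\tau,t)\in(0,\infty)^2$, put $\alpha=t/\tau$ and define $Q^\theta$ by
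\begin{gather}
\frac{dQ^\theta}{d\mu}=\prod_{j=1}^p\frac{\alpha^{\delta_j}}t\phi\Big(\frac{b_j+\alpha w_j}t\Big)=e^{n\ell(\theta,T)},\nonumber\\
\ell(\theta,T)=-\frac pn\log(\sqrt{2\pi}\,t)-\frac{B+2\alpha m+\alpha^2v}{2t^2}+\kappa\log\alpha.\label{ell}
\end{gather}
The map $x_j\mapsto Z_j=(b_j+\alpha w_j)/t$ is a bi-Lipschitz increasing bijection with derivative $(1-D_j+\alpha D_j)/t$. Hence $Q^\theta$ is a probability measure. Under it, the $Z_j$ are independent standard normal variables, independent of $(\beta,\ep)$, and
\begin{equation}\label{seq}
\beta_j+w_j=\prox_{\rho/\alpha}(\beta_j+\tau Z_j),\qquad
Q^\theta[\delta_j=1\mid\beta_j,Z_j]=\frac1\tau\frac{\partial w_j}{\partial Z_j}.
\end{equation}
The triples $(\beta_j,x_j,\delta_j)$ and the $\ep_i$ are independent under $Q^\theta$.

Let $T(\theta)=(v(\theta),m(\theta),\dots,\sigma^2)$ be the $Q^\theta$-mean of $T$. Gaussian integration by parts gives
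\begin{equation}\label{stein}
n^{-1}\sum_jE^\theta[Z_jw_j]=\tau\kappa(\theta),\qquad m(\theta)=t\tau\kappa(\theta)-\alpha v(\theta).
\end{equation}
In this notation, the equations of state evolution are
\begin{equation}\label{SE}
\tau^2=\sigma^2+v(\theta),\qquad\alpha=1-\kappa(\theta).
\end{equation}

As a function of $Z_j$, $w_j$ is $\tau$-Lipschitz and vanishes at $\rho'(\beta_j)/t$. So, by [A2], $w_j$ and $b_j$ are sub-Gaussian, uniformly for $\theta$ in a compact set. On such a set, Bernstein's inequality gives
\begin{equation}\label{bern}
Q^\theta[\,|T-T(\theta)|\ge a\,]\le Ce^{-cn\min(a^2,a)} .
\end{equation}
Moreover $T(\theta)$ is Lipschitz there. Indeed, its derivative is $n\operatorname{Cov}^\theta[T,\nabla_\theta\ell(\theta,T)]$, which is bounded because $\ell$ is affine in $T$. For the same reason, the fact that the score has mean zero reads
\begin{equation}\label{score}
(\nabla_\theta\ell)(\theta,T(\theta))=0 .
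\end{equation}

\subsection{Decomposition of the exponent}
To each $z$ we associate the parameter $\theta(z)=(\sqrt{s^2+v},\,t)$.

\begin{lemma}\label{decomp}
Let $s,v,t,q>0$ and $\kappa\le1$, and put $(\tau,t)=\theta(z)$, $\alpha=t/\tau$. Then $\cL(z)=\ell(\theta(z),T)-G(z)$, where
\[
G(z)=(1-\kappa)\,h\Big(\frac\alpha{1-\kappa}\Big)+\frac12h\Big(\frac{q\tau^2}{s^2}\Big)+\frac12\Big(\frac\nu s-\frac s\tau\Big)^2\ \ge0 .
\]
For $\kappa=1$ the first term is read as $\alpha$.
\end{lemma}
\begin{proof}
We have $t/s=\alpha\tau/s$ and $\alpha m/t^2=\nu/\tau-\alpha$. Therefore (\ref{L}) and (\ref{ell}) give
\[
\cL-\ell=\Big[(1-\kappa)\log\frac\alpha{1-\kappa}+1-\kappa-\alpha\Big]
+\Big[\log\frac\tau s-\frac{h(q)}2\Big]+\frac\nu\tau+\frac v{2\tau^2}-1 .
\]
The first bracket is minus the first term of $G$. Since $qv=s^2-\nu^2$, the second bracket equals $-\frac12h(q\tau^2/s^2)+\frac12-\nu^2/(2s^2)$. Substitute $v/\tau^2=1-s^2/\tau^2$ and complete the square.
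\end{proof}

\subsection{Localization}
Let $\cK$ be the compact set of all $z$ with
\[
s,v,t,q\in[C_0^{-1},C_0],\qquad\kappa\in[0,1],\qquad|m|,|B|,|a_1|,|a_2|,|a_3|\le C_0 .
\]
\begin{lemma}\label{apriori}
There is a constant $C_0$ such that $P[z\notin\cK]\le Ce^{-cn}$.
\end{lemma}
The proof is in Section \ref{s62}. We fix this $C_0$. Put $\Lambda_\theta(z)=\cL(z)-\ell(\theta,T)$. For any fixed $\theta$, the density of $P$ with respect to $Q^\theta\otimes dt$ on $\{z\in\cK\}$ is $\sqrt n\,A_ne^{n\Lambda_\theta}$.

\begin{theorem}\label{local}
{\rm(a)} The system (\ref{SE}) has a unique solution $\theta_*=(\tau_*,t_*)$, and $z_*=(T(\theta_*),t_*)$ belongs to $\cK$.

{\rm(b)} For $\Lambda=\Lambda_{\theta_*}$, we have $\Lambda(z_*)=0$, $\nabla\Lambda(z_*)=0$ and $A(z_*)\ge c$.

{\rm(c)} $P[\sqrt n\,|z-z_*|>a]\le Ce^{-ca^2}+Ce^{-cn}$ for all $a\ge0$.
\end{theorem}
\begin{proof}
(I) {\it A bound for small cubes.} With $\alpha$ as in Lemma \ref{decomp}, define on $\cK$
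\[
\Delta(z)=|T-T(\theta(z))|^2+(\alpha-1+\kappa)^2 .
\]
Partition $\R^9$ into cubes of side $n^{-1/2}$. Take a cube $\cC$ and a point $z_0=(T_0,t_0)\in\cC\cap\cK$, and let $\theta_0=\theta(z_0)$. By Lemma \ref{decomp}, $\Lambda_{\theta_0}(z_0)=-G(z_0)$, and on $\cK$ we have
\[
G\ge(\sqrt\alpha-\sqrt{1-\kappa})^2\ge c(\alpha-1+\kappa)^2 .
\]
By (\ref{bern}), $Q^{\theta_0}[\,|T-T_0|\le3n^{-1/2}]\le Ce^{-cn|T_0-T(\theta_0)|^2}$. Hence
\begin{equation}\label{cube}
P[z\in\cC\cap\cK]\le Ce^{-cn\Delta(z_0)}\sup_{z\in\cC\cap\cK}|A_n(z)|\,e^{n(\Lambda_{\theta_0}(z)-\Lambda_{\theta_0}(z_0))}.
\end{equation}
Every term of $\Lambda_{\theta_0}$ other than $(1-\kappa)\log(1-\kappa)$ is Lipschitz on $\cK$. Therefore
\begin{equation}\label{cube2}
P[z\in\cC\cap\cK]\le\exp\big(-cn\Delta(z_0)+C\sqrt n\log n\big).
\end{equation}
Only $O(n^{9/2})$ cubes meet $\cK$.

(II) {\it Existence.} The set $\cK$ and the continuous function $\Delta$ are unchanged by replication. If $\min_{\cK}\Delta>0$, then (\ref{cube2}) would give $P[z\in\cK]\to0$ under replication, contrary to Lemma \ref{apriori}. Thus $\Delta(z_*)=0$ for some $z_*\in\cK$. This says that $\theta_*=\theta(z_*)$ solves (\ref{SE}) and $z_*=(T(\theta_*),t_*)$. In particular $1-\kappa_*=\alpha_*\ge c$, where a star indicates the value at $z_*$.

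(III) {\it Stability.} We use the scalar saddle function of the first-order theory \cite{TAH,MM},
\[
\Psi(\tau,t)=\frac t2\Big(\tau+\frac{\sigma^2}\tau\Big)-\frac{t^2}2
+\frac1n\sum_jE\min_{w\in\R}\Big\{\frac{tw^2}{2\tau}-tZ_jw+\rho(\beta_j+w)\Big\},
\]
where the $Z_j$ are standard normal and independent of $\beta$. The minimum is attained at the $w_j$ of (\ref{seq}). Put $e_1=\tau^2-\sigma^2-v(\theta)$ and $e_2=1-\alpha-\kappa(\theta)$. The envelope theorem and (\ref{stein}) give
\[
\partial_\tau\Psi=\frac{te_1}{2\tau^2},\qquad\partial_t\Psi=\tau e_2-\frac{e_1}{2\tau}.
\]
The expression in braces is jointly convex in $(w,\tau)$ and affine in $t$. So its minimum is convex in $\tau$ and concave in $t$. The terms $t\sigma^2/(2\tau)$ and $-t^2/2$ make $\Psi$ strongly convex--concave on compact sets. Since $\nabla\Psi(\theta_*)=0$, on any compact set we obtain
\[
c|\theta-\theta_*|^2\le\Psi(\tau,t_*)-\Psi(\tau_*,t)
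\le\partial_\tau\Psi(\theta)(\tau-\tau_*)-\partial_t\Psi(\theta)(t-t_*).
\]
Thus $|\theta-\theta_*|\le C(|e_1|+|e_2|)$, which proves uniqueness. At $\theta=\theta(z)$ we have $|e_1|+|e_2|\le C\Delta(z)^{1/2}$. As $T(\theta)$ is Lipschitz, it follows that
\begin{equation}\label{stab}
|z-z_*|^2\le C\Delta(z)\qquad(z\in\cK).
\end{equation}

(IV) {\it Proof of} (b). From (\ref{stein}) and (\ref{SE}), $m_*=\alpha_*\sigma^2-t_*^2$. Hence $\nu_*=\sigma^2/\tau_*$, $q_*=\sigma^2/\tau_*^2$ and $G(z_*)=0$. Since $G\ge0$ near $z_*$, also $\nabla G(z_*)=0$. Now
\[
\Lambda(z)=\ell(\theta(z),T)-\ell(\theta_*,T)-G(z),
\]
so (\ref{score}) gives the first two assertions. Finally $(1-q_*)/v_*=\tau_*^{-2}$, $a_{1*}\le v_*$ and $a_{3*}\ge0$, whence $H(z_*)\ge\alpha_*\sigma^2/\tau_*^2$.

(V) {\it Proof of} (c). Fix a small $c_0>0$. By (\ref{cube2}) and (\ref{stab}), the cubes with $|z_0-z_*|>c_0$ have total probability at most $Ce^{-cn}$. On the other cubes $A_n$ is bounded, and (b) gives
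\[
|\nabla\Lambda_{\theta_0}(z)|\le C(|z-z_*|+|\theta_0-\theta_*|).
\]
With $d_0=\sqrt n\,|z_0-z_*|$, the bound (\ref{cube}) becomes $C\exp(-cd_0^2+Cd_0)$. Sum over the cubes with $d_0\ge a-3$ and use Lemma \ref{apriori}.
\end{proof}

\section{Asymptotic expansion for additive functionals}\label{s4}
Write $Q^*=Q^{\theta_*}$, with expectation $E^*$. Let $g:\R^3\to\R^d$ be a Borel function with $|g(\cdot)|\le L(1+|\cdot|)^L$. Put $g_j=g(\beta_j,\beta_j+w_j,b_j)$, so that under $P$ this is $g(\beta_j,\wh\beta_j,\wh b_j)$. Define
\begin{gather*}
\bS_n=\sum_{j=1}^pg_j,\qquad\bar g=n^{-1}E^*\bS_n,\qquad S_n=\frac{\bS_n-n\bar g}{\sqrt n},\\
\Xi=(U,u)=\sqrt n\,(z-z_*)\in\R^8\times\R,\qquad V_n=(S_n,\Xi).
\end{gather*}
Near $z_*$, the density of $P$ with respect to $Q^*\otimes du$ is
\[
W_n(\Xi)=A_n(z)e^{n\Lambda(z)} .
\]
Under $Q^*$, the pair $(S_n,U)$ is a normalized sum of independent centered vectors with bounded moments of all orders.

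\subsection{The Gaussian principal part}
Let $\cQ(\Xi)=\frac12\nabla^2\Lambda(z_*)[\Xi^{\otimes2}]$. Let $\mathsf C$ be the $Q^*$-covariance matrix of $(S_n,U)$, which may be singular. For a standard normal vector $\mathsf N$, put $(S,U)=\mathsf C^{1/2}\mathsf N$ and $V=(S,U,u)$, and define
\begin{equation}\label{tilt}
\sE[F(V)]=A(z_*)\int_\R E\big[F(S,U,u)\,e^{\cQ(U,u)}\big]\,du .
\end{equation}

\begin{lemma}\label{gauss}
Formula (\ref{tilt}) defines a centered Gaussian probability law. Its covariance matrix $\Sigma$ is bounded, and $\Sigma_S\ge c\,\mathsf C_S$ for the blocks corresponding to $S$.
\end{lemma}
\begin{proof}
Under replication, $W_n\to A(z_*)e^{\cQ}$ locally uniformly by Theorem \ref{local} (b). The central limit theorem under $Q^*$ then gives $EF(\Xi)\to\sE F(\Xi)$ for continuous $F$ with compact support. By Theorem \ref{local} (c), $\sE1=1$ and $\sE|\Xi|^2\le C$.

Thus $(\mathsf N,u)$ has a probability density proportional to $e^{-\Pi/2}$, with the quadratic form $\Pi=|\mathsf N|^2-2\cQ(\Xi)$. The bound on $\sE|\Xi|^2$ implies $\Pi\ge c|\Xi|^2$. Clearly also $\Pi\ge|\mathsf N|^2-C|\Xi|^2$. Combining these gives
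\[
c(|\mathsf N|^2+u^2)\le\Pi\le C(|\mathsf N|^2+u^2),
\]
and both assertions follow.
\end{proof}

\subsection{Expansion for smooth test functions}
Let $\|f\|_{N,M}=\max_{|\mathbf i|\le N}\sup_x(1+|x|)^{-M}|\partial^{\mathbf i}f(x)|$. We say that a polynomial is \emph{of type $j$} if each of its monomials has degree at most $3j$ and of the same parity as $j$.

Let $n^{-(r-2)/2}\chi_r(\xi)$ be the $r$-th cumulant of $\xi\cdot(S_n,U)$ under $Q^*$. The formal identity
\[
\exp\Big(\sum_{r\ge3}\epsilon^{r-2}\chi_r(\xi)/r!\Big)=\sum_{l\ge0}\epsilon^lP_l(\xi)
\]
defines polynomials $P_l$ of type $l$ with bounded coefficients. The next lemma is classical; see \cite{BR,GH}. We include a proof because $\mathsf C$ may be singular.

\begin{lemma}\label{classical}
For all $J,M$ there is $N$ such that
\[
\Big|E^*F(S_n,U)-\sum_{l<J}n^{-l/2}E\big[P_l(\partial)F(\mathsf C^{1/2}\mathsf N)\big]\Big|\le C\|F\|_{N,M}\,n^{-J/2}.
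\]
\end{lemma}
\begin{proof}
For $F(x)=e^{i\xi\cdot x}$, the left-hand side is at most $Cn^{-J/2}(1+|\xi|)^{3J}$. If $|\xi|\le n^{1/6}$, this follows by Taylor expansion of the logarithms of the individual characteristic functions. If $|\xi|>n^{1/6}$, each term separately obeys the bound.

For general $F$, a smooth truncation at radius $n$ changes both terms by $O(\|F\|_{N,M}n^{-J/2})$, because all moments are bounded. Fourier inversion then proves the assertion with an additional factor $n^{M+d+8}$. Apply this with a larger $J$ and discard the extra terms.
\end{proof}

\begin{theorem}\label{smooth}
Assume {\rm[A1]} and {\rm[A2]}. There are polynomials $\pi_j$ of type $j$ on $\R^{d+9}$, with bounded coefficients, $\pi_0=1$ and $\pi_j(0)=0$ for $j\ge1$, that have the following property. For all $K,M$ there is $N$ such that
\begin{equation}\label{main}
\Big|Ef(V_n)-\sum_{j<K}n^{-j/2}\,\sE\big[\pi_j(\partial)f(V)\big]\Big|\le C\|f\|_{N,M}\,n^{-K/2}.
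\end{equation}
The quantities $\theta_*$, $\bar g$, $\Sigma$ and $\pi_j$ are unchanged by replication. In particular, they do not depend on $n$ if $p/n$ is fixed and both the $\beta_j$ and the $\ep_i$ are i.i.d.\ with fixed laws.
\end{theorem}
\begin{proof}
(I) {\it Expansion of the density.} Let $R=(\mathsf r\log n)^{1/2}$, where $\mathsf r\ge1$ will be chosen. Let $\varphi$ be a smooth function with values in $[0,1]$, equal to $1$ on the unit ball and supported in the ball of radius $2$. By (\ref{crude}), $E(1+|V_n|)^{2M}$ is bounded by a power of $n$ that does not depend on $\mathsf r$. By Theorem \ref{local} (c) and the Schwarz inequality, inserting $\varphi(\Xi/R)$ into $Ef(V_n)$ costs $O(\|f\|_{0,M}n^{-K/2})$ when $\mathsf r$ is large.

By Theorem \ref{local} (b), (\ref{stirling}) and Taylor's formula, on $|\Xi|\le2R$ we have
\[
W_n(\Xi)=A(z_*)e^{\cQ(\Xi)}\Big\{\sum_{j<J}n^{-j/2}p_j(\Xi)+O(n^{-J/2}R^{3J})\Big\}.
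\]
Here $p_0=1$, and $p_j$ is of type $j$ with bounded coefficients. Put
\[
F_n(\Xi)=\varphi(\Xi/R)\,A(z_*)e^{\cQ(\Xi)}\sum_{j<J}n^{-j/2}p_j(\Xi).
\]
On the support of $F_n$, $e^{\cQ}\le n^{C\mathsf r}$. Consequently
\begin{equation}\label{Fder}
\sup|\partial^{\mathbf i}F_n|\le C_{\mathbf i,J,\mathsf r}\,n^{C_1\mathsf r},
\end{equation}
where $C_1$ does not depend on $\mathbf i$, $J$ or $\mathsf r$. Choosing first $\mathsf r$ and then $J$ large, we obtain
\begin{equation}\label{transfer}
Ef(V_n)=\int E^*\big[f(S_n,U,u)F_n(U,u)\big]\,du+O(\|f\|_{0,M}\,n^{-K/2}).
\end{equation}

(II) {\it Expansion under $Q^*$.} For each $|u|\le2R$, apply Lemma \ref{classical} to $fF_n$. By (\ref{Fder}), the total error is $O(\|f\|_{N,M}n^{-K/2})$ if $J$ is large enough. In the resulting Gaussian integrals we now remove the cutoff. By Lemma \ref{gauss}, the terms supported in $\{|\Xi|\ge R\}$ are $O(\|f\|_{N,M}n^{-c\mathsf r})$, with $c$ independent of $J$ and $\mathsf r$. So they are negligible if $\mathsf r$ was chosen large. Up to the error allowed in (\ref{main}), $Ef(V_n)$ therefore equals
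\begin{equation}\label{coef}
\sum_{j,l<J}n^{-(j+l)/2}\,\sE\Big[e^{-\cQ}\,P_l(\partial_S,\partial_U)\big(f\,p_j\,e^{\cQ}\big)\Big].
\end{equation}
The terms with $j+l\ge K$ can be dropped.

(III) {\it The form of the coefficients.} By Leibniz's rule, the $(j,l)$ term is a linear combination of expressions $\sE[\Xi^{\mathbf i}\partial^{\mathbf i'}f(V)]$. In each of them $|\mathbf i|+|\mathbf i'|$ is at most $3(j+l)$ and has the parity of $j+l$. Gaussian integration by parts either turns a factor of $\Xi^{\mathbf i}$ into a derivative of $f$, or removes two factors. Its coefficients are entries of $\Sigma$. Repeating it gives (\ref{main}) with $\pi_j$ of type $j$.

All ingredients of (\ref{coef}) other than the powers of $n$ are unchanged by replication. Taking $f=1$ and replicating shows that $\pi_j(0)=0$ for $j\ge1$.
\end{proof}

\begin{remark}\rm
Formula (\ref{coef}) is a finite algorithm for the coefficients. Its inputs are the derivatives of the explicit functions in (\ref{L}), (\ref{stirling}) and (\ref{ell}), and moments in the scalar model (\ref{seq}). For example,
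\[
\sE[\pi_1(\partial)f]=\sE\Big[f\,\Big(\nabla\log A(z_*)\cdot\Xi+\frac16\nabla^3\Lambda(z_*)[\Xi^{\otimes3}]\Big)\Big]
+\frac16\sE\big[e^{-\cQ}\chi_3(\partial)(fe^{\cQ})\big].
\]
The second term comes from skewness in the sequence model. The first comes from the interaction of the coordinates through the design.
\end{remark}

\subsection{Distribution functions and point probabilities}
For nonsmooth test functions we need a condition of Cram\'er type on a set $\mathbb D\subset\R^d$. It involves only the scalar model (\ref{seq}).
\begin{description}
\item[[A3\!\!]] $\displaystyle\frac1p\sum_{j=1}^p\big|E^*e^{i\xi\cdot g_j}\big|\le1-L^{-1}\min(|\xi|^2,1)$ for all $\xi\in\mathbb D$.
\end{description}
We will take $\mathbb D=\R$ or $\mathbb D=[-\pi,\pi]^d$. Letting $\xi\to0$ in [A3] shows that $\mathsf C_S\ge cI$, so $\Sigma_S\ge cI$ by Lemma \ref{gauss}. Let $\phi(\cdot\,;\Sigma_S)$ be the density of $N(0,\Sigma_S)$, and put
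\[
\mathsf e_{n,K}(x)=\sum_{j<K}n^{-j/2}\,\pi_j(-\partial_x,0)\,\phi(x;\Sigma_S).
\]

\begin{theorem}\label{rough}
Assume {\rm[A1]} and {\rm[A2]}, and let $K\ge1$.

{\rm(a)} If $d=1$ and {\rm[A3]} holds with $\mathbb D=\R$, then
\[
\sup_{a\in\R}\Big|P[S_n\le a]-\int_{-\infty}^a\mathsf e_{n,K}(x)\,dx\Big|\le Cn^{-K/2}.
\]

{\rm(b)} If $g$ takes values in $\mathbb Z^d$ and {\rm[A3]} holds with $\mathbb D=[-\pi,\pi]^d$, then
\[
\sup_{a\in\mathbb Z^d}\Big|n^{d/2}P[\bS_n=a]-\mathsf e_{n,K}\Big(\frac{a-n\bar g}{\sqrt n}\Big)\Big|\le Cn^{-K/2}.
\]
\end{theorem}
\begin{proof}
We first show that, for any $\epsilon\in(0,1/2)$ and any $K'$,
\begin{equation}\label{decay}
|Ee^{i\xi\cdot S_n}|\le Cn^{-K'}\qquad(|\xi|\ge n^\epsilon,\ \xi\in\sqrt n\,\mathbb D).
\end{equation}
For a real variable $\mathsf a$ with an independent copy $\mathsf a'$, we have $1-|Ee^{i\mathsf a}|^2=\frac12E|e^{i(\mathsf a-\mathsf a')}-1|^2$. It follows that, for any pair $(\mathsf a,\mathsf b)$,
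\[
1-|Ee^{i(\mathsf a+\mathsf b)}|^2\ge\tfrac12\big(1-|Ee^{i\mathsf a}|^2\big)-\operatorname{Var}[\mathsf b].
\]
Apply this under $Q^*$ to $\mathsf a=\xi\cdot g_j/\sqrt n$ and $\mathsf b=\omega\cdot Y_j/\sqrt n$. By independence and [A3],
\begin{equation}\label{cf}
\big|E^*e^{i\xi\cdot S_n+i\omega\cdot U}\big|\le\exp\big(-c\min(|\xi|^2,n)+C|\omega|^2\big).
\end{equation}
Use (\ref{transfer}) with $f=e^{i\xi\cdot S}$, $M=0$ and $2K'$ in place of $K$. Its error is uniform in $\xi$. Write $F_n(\cdot,u)$ as a Fourier integral. By (\ref{Fder}), the frequencies $|\omega|>n^{\epsilon/2}$ contribute less than any power of $1/n$. By (\ref{cf}), so do the remaining frequencies. This proves (\ref{decay}).

For $|\xi|\le n^\epsilon$, apply Theorem \ref{smooth} with $K+1$ terms and $M=1$ to $f=(e^{i\xi\cdot S}-1)/|\xi|$. The characteristic function of $S_n$ then differs from the Fourier transform of $\mathsf e_{n,K+1}$ by at most $Cn^{-(K+1)/2}|\xi|(1+|\xi|)^N$. Take $\epsilon=1/(2(N+d+1))$. The Fourier transform of $\mathsf e_{n,K+1}$ is negligible for $|\xi|>n^\epsilon$, since $\Sigma_S\ge cI$.

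Part (b) follows by Fourier inversion on $[-\pi\sqrt n,\pi\sqrt n]^d$. For (a), use Esseen's inequality \cite[XVI.3]{Fel}. Let $\mathsf d(\xi)$ be the difference of the two Fourier transforms. That inequality bounds the difference of the distribution functions by
\[
C\int_{|\xi|\le n^K}\frac{|\mathsf d(\xi)|}{|\xi|}\,d\xi+Cn^{-K}\sup|\mathsf e_{n,K+1}|=O(n^{-K/2}).
\]
In both parts the last term of $\mathsf e_{n,K+1}$ is absorbed in the error.
\end{proof}

\section{Asymptotic expansion applied to the risk, the selected model and the debiased Lasso}\label{s5}
\subsection{The risk and the selected model}
\begin{theorem}\label{appl}
Assume {\rm[A1]} and {\rm[A2]}, and let $K\ge1$.

{\rm(a)} Let $F:\R^d\to\R$ be smooth, with derivatives of polynomial growth. Then
\[
EF(\bS_n/n)=F(\bar g)+\sum_{1\le l<K}c_l\,n^{-l}+O(n^{-K}),
\]
where the $c_l$ are bounded and unchanged by replication, and the constants may depend on $F$. In particular, $n^{-1}E|\wh\beta-\beta|^2$ has such an expansion with leading term $\tau_*^2-\sigma^2$.

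{\rm(b)} The conclusion of Theorem \ref{rough} {\rm(a)} holds for $\bS_n=|\wh\beta-\beta|^2$.

{\rm(c)} For the Lasso, the conclusion of Theorem \ref{rough} {\rm(b)} holds for $\bS_n=\#\{j;\,\wh\beta_j\ne0\}$. If $p^{-1}\sum_jP[\beta_j=0]\in[L^{-1},1-L^{-1}]$, it also holds for
\[
\bS_n=\big(\#\{j;\,\wh\beta_j\ne0,\ \beta_j=0\},\ \#\{j;\,\wh\beta_j\ne0,\ \beta_j\ne0\}\big).
\]
\end{theorem}
\begin{proof}
(a) Expand $F(\bar g+S_n/\sqrt n)$ by Taylor's formula with remainder of order $2K$. All moments of $S_n$ are bounded by Theorem \ref{smooth}. Apply that theorem to each monomial of degree $r$. By parity, only the terms with $r+j$ even survive, and they carry the factor $n^{-(r+j)/2}$.

For (b) and (c) it suffices to verify [A3], enlarging $L$ if necessary. By [A2], $|\beta_j|\le C$ with probability at least $1/2$.

(b) Fix such a value of $\beta_j$. In (\ref{seq}), the map $Z_j\mapsto w_j$ is $\tau_*$-Lipschitz. It is onto $\R$ because $\rho$ is finite. The preimage of $[1,2]$ lies in a bounded interval, since $t_*Z_j=b_j+\alpha_*w_j$ and $\partial\rho$ is locally bounded. So the law of $w_j^2$ dominates $c$ times Lebesgue measure on $[1,4]$. This gives [A3] on $\R$.

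(c) Under $Q^*$, coordinate $j$ is selected when $|\beta_j+\tau_*Z_j|>\lambda/\alpha_*$. Given any value of $\beta_j$, this has probability at least $c$. Its complement has probability at least $c$ when $|\beta_j|\le C$. Now use
\[
1-|E^*e^{i\xi\cdot g_j}|^2\ge2\sum_{l=1}^dQ^*[g_j=0]\,Q^*[g_j=\mathbf e_l]\,(1-\cos\xi_l),
\]
where the $\mathbf e_l$ are the coordinate vectors, and average over $j$.
\end{proof}

\begin{remark}\rm
With $K=1$, parts (b) and (c) give normal approximations with error $O(n^{-1/2})$. Part (a) also gives an expansion in $1/n$ of the false discovery rate of the Lasso. Indeed, the false discovery proportion is a bounded function of the pair of counts divided by $n$. It is smooth in a fixed neighborhood of $\bar g$, and $\bS_n/n$ leaves that neighborhood with probability $O(n^{-K})$.
\end{remark}

\subsection{A single coordinate and the studentized debiased Lasso}
For the Lasso, let $\wh\alpha=1-\#\{j;\,\wh\beta_j\ne0\}/n$. The debiased estimator and its standard error are \cite{JM,MM}
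\[
\wh\beta^{\,d}=\wh\beta+\wh b/\wh\alpha,\qquad\wh\tau=\wh t/\wh\alpha .
\]
They may be defined arbitrarily if $\wh\alpha\,\wh t=0$, an event of exponentially small probability.

\begin{theorem}\label{coord}
Assume {\rm[A1]} and {\rm[A2]}. The following bounds hold uniformly in $j\le p$.

{\rm(a)} The law of $(\beta_j,\wh\beta_j,\wh b_j)$ is within $C/n$ in total variation of the $Q^*$-law of $(\beta_j,\beta_j+w_j,b_j)$.

{\rm(b)} For the Lasso,
\[
\sup_{\zeta\in\R}\Big|P\Big[\frac{\wh\beta^{\,d}_j-\beta_j}{\wh\tau}\le\zeta\Big]-\Phi(\zeta)\Big|\le\frac Cn .
\]
\end{theorem}

We expand the law of coordinate $j$ conditionally on the other variables, and then average by Theorem \ref{smooth}. Expansions conditional on an environment are used in the same way in \cite{Yos,PY}.

\begin{proof}
Put $\Xi'=(U',u)=\Xi-n^{-1/2}(Y_j,0)$, which does not involve coordinate $j$. Let
\[
\Omega_n=\{|\Xi'|\le\log n,\ |Y_j|\le\log^3n\}.
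\]
On $\{|\Xi|\le\log n\}$ we have $W_n\le Ce^{C\log^2n}$, while $Q^*[\,|Y_j|>\log^3n]\le Ce^{-c\log^3n}$. Together with Theorem \ref{local} (c), this shows that $P[\Omega_n^c]$ is smaller than any power of $1/n$.

On $\Omega_n$, Theorem \ref{local} (b) and (\ref{stirling}) give
\[
\log\frac{W_n(\Xi)}{W_n(\Xi')}=n^{-1/2}\nabla_U\cQ(\Xi')\cdot Y_j+O\big(n^{-1}(1+|\Xi'|+|Y_j|)^3\big).
\]
Condition on $\Omega_n$ and on all variables other than $(\beta_j,x_j,\delta_j)$. This triple then has, with respect to its $Q^*$-law, the density
\begin{equation}\label{cond}
1_{\{|Y_j|\le\log^3n\}}\Big\{1+n^{-1/2}\nabla_U\cQ(\Xi')\cdot(Y_j-E^*Y_j)+O\big(n^{-1}(1+|\Xi'|+|Y_j|)^4\big)\Big\}.
\end{equation}
Theorem \ref{smooth} gives $E\Xi=O(n^{-1/2})$ and bounded moments of $\Xi$. By (\ref{cond}), $E[|Y_j|1_{\Omega_n}]\le C$. Hence
\begin{equation}\label{mean}
E[\Xi'1_{\Omega_n}]=O(n^{-1/2}),\qquad E[|\Xi'|^41_{\Omega_n}]\le C .
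\end{equation}

(a) Integrate (\ref{cond}) over an arbitrary Borel set. The result is the $Q^*$-probability of that set plus
\begin{equation}\label{lin}
n^{-1/2}\,\mathbf l\cdot\Xi'+O\big(n^{-1}(1+|\Xi'|)^4\big),
\end{equation}
where the vector $\mathbf l$ is deterministic and uniformly bounded. Take expectations and use (\ref{mean}).

(b) On $\Omega_n$, the statistic equals $(b_j+\wh\alpha w_j)/t$ with $\wh\alpha=1-\kappa>0$. For fixed $(\wh\alpha,t)$, both this expression and $Z_j=(b_j+\alpha_*w_j)/t_*$ are strictly increasing in $x_j$. So the statistic is at most $\zeta$ if and only if
\[
Z_j\le\tilde\zeta:=\frac{t\zeta+(\alpha_*-\wh\alpha)\,\mathsf w(\wh\alpha,t)}{t_*},\qquad
\mathsf w(\alpha,t)=\operatorname{median}\Big\{\frac{t\zeta-\lambda}\alpha,\ -\beta_j,\ \frac{t\zeta+\lambda}\alpha\Big\}.
\]
Near $(\alpha_*,t_*)$, both $\mathsf w$ and its Lipschitz constant are $O(1+|\zeta|)$, uniformly in $\beta_j$. Since $\alpha_*-\wh\alpha=n^{-1/2}U'_4+\delta_j/n$,
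\[
\tilde\zeta=\zeta+\frac{\zeta u+\mathsf w(\alpha_*,t_*)U'_4}{t_*\sqrt n}+O\big(n^{-1}(1+|\zeta|)(1+|\Xi'|)^2\big).
\]
In particular $|\tilde\zeta-\zeta|=o(1)(1+|\zeta|)$ on $\Omega_n$. Thus $\phi$ and $\phi'$ are $O(e^{-\zeta^2/4})$ between $\zeta$ and $\tilde\zeta$.

Under $Q^*$, $Z_j$ is standard normal and independent of $\beta_j$, and $|Y_j|\le C(1+Z_j^2)$. Integrate (\ref{cond}) over $\{Z_j\le\tilde\zeta\}$, bounding the remainder in $\tilde\zeta$ from above and below. Uniformly in $\zeta$, the result is $\Phi(\zeta)$ plus an expression (\ref{lin}), with
\[
\mathbf l\cdot\Xi'=\frac{\phi(\zeta)}{t_*}\big(\zeta u+E^*[\mathsf w(\alpha_*,t_*)]\,U'_4\big)
+\nabla_U\cQ(\Xi')\cdot E^*\big[(Y_j-E^*Y_j)1_{\{Z_j\le\zeta\}}\big].
\]
Again (\ref{mean}) completes the proof.
\end{proof}

\section{Proof of Proposition \ref{density} and Lemma \ref{apriori}}\label{s6}
\subsection{Proof of Proposition \ref{density}}\label{s61}
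We condition on $(\beta,\ep)$ with $\ep\ne0$.

\medskip\noindent
(I) {\it The density of the score.} Fix $w\ne0$. Put $r=\ep-Xw$, $t=|r|/\sqrt n$ and $e=w/|w|$. In this step and the next, $b$ stands for $X^\top r$, and $z$ is computed from $(w,b,\delta,\ep,t)$.

Let $r_1=r\cdot\ep/|\ep|$ and $r_2=|r|^2-r_1^2$. These variables are independent, with laws $N(s\sqrt n,v)$ and $v\chi^2_{n-1}$. Given $r$, the component of $b$ orthogonal to $e$ has law $N(0,t^2I_{p-1})$. The other component is $b_\parallel=b\cdot e=m\sqrt{n/v}$. Since $\ep\cdot r=|r|^2+w\cdot b=nt\nu$,
\[
r_1=\frac{\sqrt n\,t^2+\sqrt v\,b_\parallel}s,\qquad r_2=nt^2-r_1^2=\frac{nt^2vq}{s^2},\qquad
\Big|\frac{\partial(r_1,r_2)}{\partial(b_\parallel,t)}\Big|=\frac{2nt\sqrt v}s .
\]
The half-plane $r_2>0$ corresponds bijectively to $\{t>0,q>0\}$. Furthermore,
\[
\frac{|r-\ep|^2}v-\frac{b_\parallel^2}{t^2}=\frac nv\big\{t^2-2t\nu+s^2-(\nu-t)^2\big\}=nq .
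\]
Multiplying the three densities and the Jacobian, we find that $(b,t)$ has the density
\begin{equation}\label{fw}
\frac{2s}v\Big(\frac ts\Big)^{n-1}\psi_n(q)\prod_{j=1}^p\frac1t\phi\Big(\frac{b_j}t\Big).
\end{equation}

\noindent
(II) {\it The conditional determinant.} Let $I=\{j;\,\delta_j=1\}$, so $|I|=k$. We claim that
\begin{equation}\label{det}
E\big[\det(X_I^\top X_I)\mid r,b\big]=(n)_k\,n^{-k}H_n(z).
\end{equation}
This is trivial for $k=0$, so let $k\ge1$. Rotate $\R^n$ so that $r$ lies on the first axis. The first row of $X$ becomes $b^\top/(\sqrt n\,t)$. Call the matrix of the remaining $n-1$ rows $\tilde X$. The vector $\tilde Xe$ is determined by $r$, and
\[
|\tilde Xe|^2=\frac{|\ep|^2-n\nu^2}{|w|^2}=q .
\]
The restriction of $\tilde X$ to $e^\perp$ is Gaussian with entries of variance $1/n$, and is independent of $(r,b)$.

Each $k\times k$ minor of $X_I$ is affine in $\tilde Xe$, because $\tilde Xe$ enters through a matrix of rank one. By the Cauchy--Binet formula, the left-hand side of (\ref{det}) is a polynomial of degree at most two in $\tilde Xe$. It is invariant under orthogonal transformations of $\tilde Xe$, so it is affine in $|\tilde Xe|^2$. We may therefore replace $\tilde Xe$ by an independent isotropic Gaussian vector with mean squared norm $q$. The rows of $\tilde X_I$ are then independent and centered Gaussian, with covariance $\mathsf M/n$, where
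\[
\mathsf M=I_k-(1-\gamma)e_Ie_I^\top .
\]

Again by Cauchy--Binet, an $l\times l$ minor of $\tilde X_I^\top\tilde X_I$ has expectation $(n-1)_l\,n^{-l}$ times the same minor of $\mathsf M$. Use the identity $\det(\mathsf W+\mathsf v\mathsf v^\top)=\det\mathsf W+\mathsf v^\top\operatorname{adj}(\mathsf W)\mathsf v$. The left-hand side of (\ref{det}) becomes
\[
\frac{(n)_k}{n^k}\Big\{(1-\kappa)\det\mathsf M+\frac{b_I^\top\operatorname{adj}(\mathsf M)\,b_I}{nt^2}\Big\}.
\]
Here $\det\mathsf M=1-(1-\gamma)a_1/v$ and $\operatorname{adj}(\mathsf M)=(\det\mathsf M)I_k+(1-\gamma)e_Ie_I^\top$. This proves (\ref{det}).

\medskip\noindent
(III) {\it The Kac--Rice step.} Now let $w(x)$ and $b(x)$ be as in (\ref{minty}). Put
\[
\mathcal F(x)=b(x)-X^\top(\ep-Xw(x)),\qquad t(x)=|\ep-Xw(x)|/\sqrt n .
\]
The map $\mathcal F$ is Lipschitz. By multilinearity in the columns, for a.e.\ $x$,
\begin{equation}\label{jac}
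\det\mathcal F'(x)=\sum_{\delta\in\{0,1\}^p}\det(X_I^\top X_I)\prod_jD_j^{\delta_j}(1-D_j)^{1-\delta_j}\ \ge0 .
\end{equation}

The solutions of $\mathcal F(x)=\vartheta$ correspond to the minimizers of (\ref{est}) with the term $-\vartheta\cdot\beta'$ added. They form a convex set, since the residual is the same for all minimizers. For small $\vartheta$ this set is nonempty and uniformly bounded. By the area formula for Lipschitz maps \cite[Section 3.3]{EG}, it is at most countable for a.e.\ $\vartheta$. Hence it is a single point $x_\vartheta$ for a.e.\ small $\vartheta$. By Lemma \ref{unique}, $x_\vartheta\to\wh x$ a.s.\ as $\vartheta\to0$.

Let $F$ be continuous, with compact support in $\{(x,t);\,w(x)\ne0,\ t>0\}$. Let $\mathsf k$ be a probability density supported near $0$. The area formula gives
\[
\int\mathsf k(\vartheta)\,F(x_\vartheta,t(x_\vartheta))\,d\vartheta
=\int\mathsf k(\mathcal F(x))\,F(x,t(x))\det\mathcal F'(x)\,dx .
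\]
Take expectations. By (\ref{fw}), (\ref{det}) and (\ref{jac}), the right-hand side becomes $\int\mathsf k(\vartheta)\mathcal I(\vartheta)\,d\vartheta$. Here $\mathcal I(\vartheta)$ is the integral of $F$ against (\ref{dens}) over $(x,\delta,t)$, with $b(x)$ replaced by $b(x)-\vartheta$. For $n\ge4$ the function $\psi_n$ is continuous, so $\mathcal I$ is continuous by dominated convergence. Shrinking the support of $\mathsf k$ to $0$ yields $EF(\wh x,\wh t\,)=\mathcal I(0)$.

Thus the law of $(\wh x,\wh t\,)$ is the marginal of (\ref{dens}). Each summand in $\delta$ is nonnegative by (\ref{det}). Draw $\wh\delta$ with conditional probabilities proportional to these summands. \qed

\subsection{Proof of Lemma \ref{apriori}}\label{s62}
Every assertion below holds outside an event of probability $Ce^{-cn}$. By [A2], Bernstein's inequality and the usual bound on the norm of a Gaussian matrix,
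\[
\|X\|\le C,\qquad\sigma^2/2\le s^2\le C,\qquad\sum_j\big(\beta_j^2+\rho'(\beta_j)^2\big)\le Cn .
\]
Then (\ref{crude}) gives $t\le C$, $B\le C$, $|\wh w|_1\le Cn$ and $|X\wh w|\le C\sqrt n$.

\medskip\noindent
(I) {\it Upper bound for $v$.} Let $\mathcal T=\{w;\,|w|=1,\ |w|_1\le\sqrt{\eta n}\}$. For any $a>0$, its Gaussian width satisfies
\[
E\sup_{w\in\mathcal T}Z\cdot w\le a\sqrt{\eta n}+\big(p\,E(|Z_1|-a)_+^2\big)^{1/2}.
\]
Choosing $a$ large and then $\eta$ small, we make this at most $\sqrt n/4$. Gordon's inequality \cite{Gor} states that $\sqrt n\,E\inf_{\mathcal T}|Xw|$ is at least $E\chi_n$ minus the width, where $\chi_n$ is the norm of a standard normal vector in $\R^n$. By Gaussian concentration, $\inf_{\mathcal T}|Xw|\ge1/2$. Hence either $|\wh w|\le2|X\wh w|$ or $|\wh w|\le|\wh w|_1/\sqrt{\eta n}$. In both cases $v\le C$. The bounds on $m,a_1,a_2,a_3$ follow.

\medskip\noindent
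(II) {\it Lower bound for $v$.} Choose $M_0$ such that $P[|\beta_j|\le M_0]\ge1/2$ for all $j$. Let $M_1$ bound $\partial\rho$ on $[-M_0-1,M_0+1]$. Given $\ep$, the coordinates of $X^\top\ep$ are independent $N(0,s^2)$ variables, independent of $\beta$. So at least $cn$ indices satisfy $|\beta_j|\le M_0$ and $|(X^\top\ep)_j|\ge M_1+1$. Since $\wh b=X^\top\ep-X^\top X\wh w$, each of these indices satisfies $|\wh w_j|\ge1$ or $|(X^\top X\wh w)_j|\ge1$. Thus $(1+\|X\|^4)|\wh w|^2\ge cn$.

\medskip\noindent
(III) {\it Lower bound for $t$.} Condition on $(\beta,\ep)$ and fix $I$ with $|I|\le n/4$. The vector $y'=\ep+X_{I^c}\beta_{I^c}$ satisfies
\[
|y'|^2\ge|\ep|^2+2\ep\cdot X_{I^c}\beta_{I^c}\ge|\ep|^2/2 .
\]
The range of $X_I$ is a uniformly distributed subspace, independent of $y'$. Therefore
\[
\operatorname{dist}(y,\operatorname{ran}X_I)=\operatorname{dist}(y',\operatorname{ran}X_I)\ge|y'|/2\ge c_0\sqrt n
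\]
for a constant $c_0>0$. There are at most $(eL/\eta)^{\eta n}$ sets with $|I|\le\eta n$. So for small $\eta>0$, the bound holds simultaneously for all of them.

Let $I=\{j;\,|\wh\beta_j|>\epsilon\}$, where the constant $\epsilon>0$ is so small that $|X_{I^c}\wh\beta_{I^c}|\le c_0\sqrt n/2$. If $|I|\le\eta n$, it follows that $t\ge c_0/2$. Otherwise, note that $|\wh b_j|\ge\min\{\rho(\epsilon),\rho(-\epsilon)\}/\epsilon>0$ for $j\in I$. Then $\|X\|\,|\wh r|\ge|\wh b|\ge c\sqrt n$. In both cases $t\ge c$.

\medskip\noindent
(IV) {\it Bounds for $\kappa$ and $q$.} On the event where the preceding bounds hold, Proposition \ref{density} applies. It gives $\kappa\le1$ and $0<q\le s^2/v\le C$. On this event, the density (\ref{dens}) relative to $Q^{(1,1)}\otimes dt$ is at most $C^nq^{(n-3)/2}$. So the part of the event where $q<q_0$ has probability at most $C^nq_0^{(n-3)/2}$. This is at most $e^{-n}$ for a sufficiently small constant $q_0>0$. \qed

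\end{document}
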